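\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Shift-Couplings and the Critical Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study when two Brownian motions can be made to meet by choosing their correlation and their speeds without looking into the future. We show that this is possible for every metric on $\R^3$ which is uniformly equivalent to the Euclidean one, and on every normal covering of a closed manifold whose volume growth is at most quartic. No curvature or smallness condition is needed. The exponent four is optimal: for each $n\geq5$ we construct a periodic metric on $\R^n$ for which every such coupling fails. Consequently, in these dimensions no two-point comparison function can prove the De Giorgi--Nash or Krylov--Safonov estimate.
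\end{abstract}

\maketitle

\section{Introduction}
Bounded harmonic functions on a stochastically complete manifold are constant if and only if any two Brownian motions admit a successful \emph{shift-coupling}, that is, a joint construction in which their paths agree eventually up to a shift of time \cites{}\cite{AT,CG}. The couplings supplied by this theorem may depend on the whole future of the paths. Those used in analysis are \emph{co-adapted}: they are steered using only the past. Their analytic counterpart is the method of doubling the variables of Ishii and Lions \cite{IL}; see \cite{PP} for the relation between the two.

Brownian motion for a metric on $\R^n$ which is uniformly equivalent to the Euclidean one always has the Liouville property \cite{Mos}. The known co-adapted constructions need much more. The reflection coupling of Lindvall and Rogers \cite{LR,CL} requires a diffusion matrix which varies little in space, a limitation discussed in \cite[Section 1]{BK}. The mirror coupling of Kendall and Cranston \cite{Ken86,Cra} is successful when the Ricci curvature is non-negative. For random walks with measurable coefficients, Arroyo and Parviainen \cite{AP} obtain a H\"older estimate by coupling when the ellipticity ratio is below $(n+1)/(n-1)$, and they give examples in which their comparison function fails for large ratios. This leaves open whether such restrictions belong to the particular constructions or to the method. We address the question in the form which corresponds to the Liouville property and to elliptic equations, where each particle may be run on its own adapted clock. The answer turns out to depend on the dimension.

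In the second section we define co-adapted shift-couplings and reduce their construction to estimates for the value function of a control problem. The value function satisfies a differential inequality which relates its mixed Hessian to its two partial Laplacians.

In the third section we derive an energy estimate from this inequality and use it twice. We show that a successful coupling exists for every metric on $\R^2$ or $\R^3$ uniformly equivalent to the Euclidean one, however large the ellipticity ratio (Theorem \ref{three}). We then show that one exists on every normal covering of a closed manifold with volume growth $O(R^4)$, and so for every periodic metric on $\R^4$ (Theorem \ref{four}). The estimate is modelled on the theory of the $2$-Hessian operator \cite{Rei,TW}, whose critical dimension is four.

In the last section we show that the exponent is optimal. For every $n\geq5$ we construct a periodic metric on $\R^n$ for which no co-adapted shift-coupling of distinct points is successful (Theorem \ref{five}). The construction combines the disjoint pipes of \cite{DS} with correctors on many separated scales, as in reiterated homogenization \cite{BLP}. In contrast with the examples in \cite{AP}, it excludes all comparison functions at once (Corollary \ref{doubling}).

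Thus successful co-adapted shift-couplings exist for all periodic metrics on $\R^n$ if and only if $n\leq4$. Without periodicity our results decide every dimension except $n=4$, which we leave open.

\section{Shift-Couplings}
\subsection{Preliminaries}
Let $M$ be a smooth, connected, complete Riemannian manifold of dimension at least two. We write $\Delta=\dv\nabla$ and normalize Brownian motion to have generator $\Delta$.

\begin{definition}
A \emph{co-adapted shift-coupling} consists of continuous $M$-valued processes $X,Y$ and continuous non-decreasing processes $S^1,S^2$ starting at $0$, all adapted to one filtration, such that
\[ f(X_t)-\int_0^t\Delta f(X)\,dS^1 \quad\textrm{and}\quad f(Y_t)-\int_0^t\Delta f(Y)\,dS^2 \]
are local martingales for every smooth $f$. It is \emph{successful} if, almost surely, $X_t=Y_t$ for some $t$.
\end{definition}

So $X$ and $Y$ are Brownian motions run with the clocks $S^1$ and $S^2$. The choice $S^1_t=S^2_t=t$ gives the usual co-adapted couplings. Adapted time changes occur, for example, in the scaling coupling of \cite{Pas}.

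The class of pairs $(X,Y)$ does not change if $\Delta$ is multiplied by a smooth positive function. If $n\geq3$ and $A$ is a smooth positive definite symmetric matrix field on $\R^n$, then
\begin{equation}\label{metric}
g=\rho A^{-1},\quad \rho=(\det A)^{1/(n-2)}, \qquad\textrm{satisfies}\qquad \Delta_g=\rho^{-1}\dv(A\nabla).
\end{equation}
Our results on $\R^n$, $n\geq3$, are therefore also results about divergence form operators.

In this section and the next we consider two cases. Either $M$ is $\R^n$ with some metric and $G$ is the trivial group, or $M$ is a normal covering of a closed manifold with deck group $G$. Let $Q=(M\times M)/G$, where $G$ acts diagonally. Since $Q$ is locally a Riemannian product, a function $V$ on $Q$ has partial gradients $\nabla_1V,\nabla_2V$, partial Laplacians $\Delta_1V,\Delta_2V$ and a mixed Hessian $V_{12}=\nabla_1\nabla_2V$. We write $|V_{12}|$ for the Hilbert--Schmidt norm, and $\Delta=\Delta_1+\Delta_2$ on $Q$.

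We need one fact about the mirror coupling \cite{Ken86,Cra}. While the two particles stay in a compact set and are sufficiently close, their distance is a constant multiple of a real Brownian motion plus a bounded drift. Hence the diagonal has an open neighborhood $\mathcal U\subset Q$ from each point of which the mirror coupling, stopped no later than time $1$, meets with probability at least $1/2$.

\subsection{A Control Problem}
We treat couplings as controls, as in \cite[Section 2]{Ken07}. Choose smooth $G$-invariant vector fields $E_0,\ldots,E_m$ on $M$ with $\Delta=E_0+\sum_{i\geq1}E_i^2$, and let $E_i^1,E_i^2$ be their copies in the two factors. A \emph{control value} is a triple $\kappa=(u,v,O)$, where $u,v\in[0,1]$ and $O$ is an $m\times m$ matrix of operator norm at most $1$. Put
\[ L_\kappa=u\Delta_1+v\Delta_2+2\sqrt{uv}\sum_{i,j\geq1}O_{ij}E_i^1E_j^2 . \]

Fix $T\geq1$ and smooth functions $\chi,f:Q\to[0,1]$ such that $\chi$ has compact support and $1-f$ has compact support in $\mathcal U$. Embed $Q$ properly in a Euclidean space by a map $\iota$. Let $W,W'$ be independent standard Brownian motions in $\R^m$. For a progressively measurable control $\kappa_t$ consider the It\^o equation
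\[ dp_t=\sqrt2\,\chi\Big(\sqrt{u_t}\sum_iE_i^1\iota\,dW^i_t+\sqrt{v_t}\sum_jE^2_j\iota\,d\widetilde W^j_t\Big)+\chi^2L_{\kappa_t}\iota\,dt, \]
where $d\widetilde W=O_t^{\top}dW+(I-O_t^\top O_t)^{1/2}dW'$. Its solution stays on $Q$ and has generator $\chi^2L_{\kappa_t}$. It lifts to a co-adapted shift-coupling with clocks $\int\chi^2u\,dt$ and $\int\chi^2v\,dt$. Let
\[ V_t(p)=\inf\E_pf(p_t), \qquad V=\frac1T\int_0^TV_t\,dt, \qquad \eps=\frac1T, \]
where the infimum is over all controls.

The coefficients of the equation and the function $f$ extend to the ambient space with all derivatives bounded, uniformly in $\kappa$. We may therefore use two standard facts \cite[Chapters 2--4]{Kry}. First, the functions $p\mapsto\E_pf(p_t)$ have first and second derivatives bounded uniformly in the control and in $t\leq T$. Second, $V_t(p)$ is continuous in $(t,p)$ and satisfies Bellman's principle $V_{t+s}(p)=\inf\E_pV_t(p_s)$.

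\begin{proposition}\label{envelope}
We have $0\leq V_T\leq V\leq f$. On the interior $\Omega$ of $\{\chi=1\}$ the function $V$ belongs to $W^{2,\infty}_{\rm loc}$, and $a=\Delta_1V+\eps$ and $b=\Delta_2V+\eps$ satisfy, almost everywhere,
\begin{equation}\label{admissible}
a\geq0,\qquad b\geq0,\qquad |V_{12}|^2\leq ab .
\end{equation}
\end{proposition}

\begin{proof}
The control $u=v=0$ shows that $V_t$ is non-increasing in $t$. As $V_0=f$, the first claim follows. For any constant control, Bellman's principle gives
\begin{equation}\label{sub}
\E_pV(p_s)\geq\frac1T\int_s^{T+s}V_t(p)\,dt\geq V(p)-\eps s .
\end{equation}
When $\kappa=(1,1,0)$ the process is Brownian motion on $Q$ until it leaves $\Omega$. Hence $\Delta V\geq-\eps$ on $\Omega$ in the sense of distributions. On the other hand, each $V_t$ is an infimum of functions with uniformly bounded derivatives up to order two, so the distributional Hessian of $V$ is locally bounded above. A matrix of measures which is bounded above and whose trace is bounded below is bounded. Thus $V\in W^{2,\infty}_{\rm loc}(\Omega)$.

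At almost every $p\in\Omega$ the function $V$ has a second order Taylor expansion. There (\ref{sub}) gives $L_\kappa V(p)\geq-\eps$ for all $\kappa$. We have $\sum_{i,j}V_{12}(E_i,E_j)^2=|V_{12}|^2$, so we may take $O_{ij}=-V_{12}(E_i,E_j)/|V_{12}|$, or $O=0$ if $V_{12}=0$. It follows that $ua+vb-2\sqrt{uv}\,|V_{12}|\geq0$ whenever $\max(u,v)=1$. By homogeneity this holds for all $u,v\geq0$, which is (\ref{admissible}).
\end{proof}

\begin{lemma}\label{iteration}
Suppose that there is $c>0$ such that for each $p\in Q$ one can choose $\chi,f,T$ with $V(p)<1-c$. Then every pair of points of $M$ has a successful co-adapted shift-coupling.
\end{lemma}

\begin{proof}
Given $p$, pick a control with $\E_pf(p_T)<1-c$. By continuity the same control satisfies this inequality for all starting points near $p$, and then $p_T\in\mathcal U$ with probability at least $c$. Partition $Q$ into countably many Borel sets, each contained in one such neighborhood.

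We now proceed in rounds, with fresh driving noise in each. A round runs the control assigned to the current position, followed by the stopped mirror coupling if the pair is then in $\mathcal U$. Every round has finite length at least $1$. Given the past, it produces a meeting with probability at least $c/2$. So some round does, almost surely.
\end{proof}

\section{Successful Couplings}
\subsection{Energy Estimates}
Let $V,a,b,\Omega$ be as in Proposition \ref{envelope}, and put
\[ e_1=|\nabla_1V|^2,\qquad e_2=|\nabla_2V|^2,\qquad \nu=a+b,\qquad P=be_1+ae_2 . \]
Since $\nabla_1e_2=2V_{12}(\,\cdot\,,\nabla_2V)$, and symmetrically for $e_1$, we get from (\ref{admissible}) that
\begin{equation}\label{cross}
|\nabla_1e_2|\leq2\sqrt{\nu P},\qquad |\nabla_2e_1|\leq2\sqrt{\nu P}.
\end{equation}
Thus, when $P$ is small, the energy density in one variable is almost independent of the other variable. In the next two lemmas $\varphi\geq0$ is a Lipschitz function with compact support in $\Omega$, integrals are over $Q$, and $C$ is an absolute constant.

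\begin{lemma}\label{cacc}
Let $\Theta=1-V+\eps$. Then
\begin{align}
\int\varphi^2|\nabla V|^2&\leq C\int\big(|\nabla\varphi|^2\Theta^{1/2}+\eps^{1/2}\varphi^2\big),\label{c1}\\
\int\varphi^2\nu&\leq2\Big(\int|\nabla\varphi|^2\Big)^{1/2}\Big(\int\varphi^2|\nabla V|^2\Big)^{1/2}+2\eps\int\varphi^2.\label{c2}
\end{align}
In particular,
\begin{equation}\label{c3}
\int\varphi^2\big(\nu+|\nabla V|^2\big)\leq C\int\big(|\nabla\varphi|^2+\eps^{1/2}\varphi^2\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\eps\leq\Theta\leq2$ and $\Delta\Theta=2\eps-\nu\leq2\eps$. Multiplying by $\varphi^2\Theta^{-1/2}$ and integrating by parts gives
\[ \frac12\int\varphi^2\Theta^{-3/2}|\nabla\Theta|^2\leq2\int\varphi\,\Theta^{-1/2}|\nabla\varphi||\nabla\Theta|+2\eps^{1/2}\int\varphi^2 . \]
Young's inequality and $\Theta\leq2$ yield (\ref{c1}). Multiplying $\nu=\Delta V+2\eps$ by $\varphi^2$ yields (\ref{c2}).
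\end{proof}

The next estimate is the main point. It is a two-point version of the fact that the cofactor matrix of the $2$-Hessian operator is divergence free \cite{Rei}.

\begin{lemma}\label{energy}
We have
\[ \int\varphi^2P\leq\int\big(8|\nabla\varphi|^2+4\eps\varphi^2\big)\big(\nu+|\nabla V|^2\big). \]
\end{lemma}

\begin{proof}
Define a symmetric bilinear form on tangent vectors $\xi=(\xi_1,\xi_2)$ of $Q$ by
\[ \mathcal A(\xi,\xi)=b|\xi_1|^2+a|\xi_2|^2-2V_{12}(\xi_1,\xi_2). \]
By (\ref{admissible}), $0\leq\mathcal A(\xi,\xi)\leq\nu|\xi|^2$. Derivatives in different factors commute, so for smooth $V$,
\begin{multline*}
\dv_1\big(\Delta_2V\,\nabla_1V-V_{12}(\,\cdot\,,\nabla_2V)\big)\\
=\Delta_1V\Delta_2V-|V_{12}|^2+\la\nabla_1\Delta_2V,\nabla_1V\ra-\la\nabla_2\Delta_1V,\nabla_2V\ra .
\end{multline*}
When we add the same identity with the factors exchanged, the third derivatives cancel. The resulting identity holds weakly for $V\in W^{2,\infty}_{\rm loc}$, by approximation in $W^{2,2}_{\rm loc}$. Therefore
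\begin{align*}
\dv(\mathcal A\nabla V)&=2\big(\Delta_1V\Delta_2V-|V_{12}|^2\big)+\eps\Delta V\\
&=2\big(ab-|V_{12}|^2\big)-\eps\nu\ \geq\ -\eps\nu .
\end{align*}
We test this against $\varphi^2V$. Using $0\leq V\leq1$ and the Cauchy--Schwarz inequality for $\mathcal A$, we obtain
\begin{equation}\label{T}
\int\varphi^2\mathcal A(\nabla V,\nabla V)\leq\int\big(4|\nabla\varphi|^2+2\eps\varphi^2\big)\nu .
\end{equation}

Next, $P=\mathcal A(\nabla V,\nabla V)+\la\nabla_1e_2,\nabla_1V\ra$. Integrating by parts in the first factor,
\begin{multline*}
\int\varphi^2(1+V)\la\nabla_1e_2,\nabla_1V\ra=-\int\varphi^2(1+V)e_2\Delta_1V-\int\varphi^2e_1e_2\\
-2\int\varphi(1+V)e_2\la\nabla_1\varphi,\nabla_1V\ra .
\end{multline*}
The first term on the right is at most $2\eps\int\varphi^2e_2$, as $\Delta_1V\geq-\eps$. The last is at most $\int\varphi^2e_1e_2+4\int|\nabla\varphi|^2e_2$. Since $1\leq1+V\leq2$ and $P\geq0$, it follows that
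\[ \int\varphi^2P\leq2\int\varphi^2\mathcal A(\nabla V,\nabla V)+\int\big(4|\nabla\varphi|^2+2\eps\varphi^2\big)e_2 , \]
and (\ref{T}) completes the proof.
\end{proof}

\subsection{Uniformly Elliptic Metrics}
We first apply these estimates at a single scale.

\begin{theorem}\label{three}
Let $n\in\{2,3\}$ and let $g$ be a smooth metric on $\R^n$ with $\Lambda^{-1}I\leq g\leq\Lambda I$ for some $\Lambda\geq1$. Then every pair of points has a successful co-adapted shift-coupling.
\end{theorem}

\begin{remark}
Unlike the results of \cite{LR,CL,Ken86,Cra}, the theorem restricts neither $\Lambda$ nor the derivatives of $g$. The price is the use of two clocks. The proof relies on Moser's weak Harnack inequality, so it is not a new proof of the Liouville property.
\end{remark}

\begin{proof}
In this proof $C,c,c_0,c_1$ depend only on $n$ and $\Lambda$. Riemannian and Euclidean lengths and volumes are comparable. We write $B(y,r)$ for Euclidean balls in $\R^n$, and $\mathcal B_r$ for the ball of radius $r$ about the origin in $Q=\R^{2n}$.

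We verify the hypothesis of Lemma \ref{iteration}. A dilation, followed by multiplication of the metric by a constant, preserves $\Lambda$ and changes Brownian motion only by a constant time change. So we may assume that $p\in\mathcal B_4$. Choose $\chi=1$ on $\mathcal B_{20}$, and choose $f$ to vanish on a neighborhood of the part of the diagonal in $\overline{\mathcal B}_{20}$. Then $V$ vanishes there too.

Let $\omega=\int_{\mathcal B_8}\Theta$, so that $c\eps\leq\omega\leq C$. By (\ref{c1}), (\ref{c2}) and Lemma \ref{energy},
\begin{equation}\label{small}
\int_{\mathcal B_7}\big(\nu+|\nabla V|^2\big)\leq C\omega^{1/4},\qquad \int_{\mathcal B_6}P\leq C\omega^{1/4}.
\end{equation}
For $0<r\leq1$ and a function $h$ on $Q$ put
\[ [h]_r=\int_{B(0,1)}\frac1{|B(y,r)|}\int_{B(y,r)}h(x,y)\,dx\,dy . \]
The region of integration is covered by $Cr^{-n}$ balls of radius $3r$ in $\R^{2n}$. By (\ref{c3}), the integral of $\nu$ over each of them is at most $Cr^{2n-2}$. Together with (\ref{small}) this gives
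\[ [\nu]_r\leq Cr^{-2},\qquad [P]_r\leq Cr^{-n}\omega^{1/4}. \]
Now apply the $L^1$ Poincar\'e inequality in $x$, for fixed $y$, and then (\ref{cross}):
\[ \big|[e_2]_{r/2}-[e_2]_r\big|\leq Cr\big[|\nabla_1e_2|\big]_r\leq Cr[\nu]_r^{1/2}[P]_r^{1/2}\leq Cr^{-n/2}\omega^{1/8}. \]
Since $[e_2]_1\leq C\omega^{1/4}$, summation over dyadic radii shows that
\begin{equation}\label{morrey}
[e_2]_r\leq Cr^{-n/2}\omega^{1/8}\qquad\textrm{for } r=1,\tfrac12,\tfrac14,\ldots
\end{equation}

We next exchange the order of averaging. For $r\leq1/2$ let
\[ I(r)=\int_{B(0,1/2)}\frac1{|B(x,r)|}\int_{B(x,r)}V(x,y)\,dy\,dx . \]
The region of integration lies in that of $[\,\cdot\,]_r$. The Poincar\'e inequality in $y$ and (\ref{morrey}) give, for dyadic $r$,
\[ |I(r/2)-I(r)|\leq Cr[e_2]_r^{1/2}\leq Cr^{1-n/4}\omega^{1/16}. \]
As $n<4$, these bounds are summable. As $I(r)=0$ for small $r$, we get $I(1/2)\leq C\omega^{1/16}$. But $V\geq1-\Theta$, so $I(1/2)\geq c-C\omega$. Therefore $\omega\geq c_0>0$.

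Finally, $\Theta\geq0$ and $\Delta\Theta\leq2\eps$ on $\mathcal B_{20}$. The weak Harnack inequality \cite[Theorem 8.18]{GT} gives $\omega\leq C(\inf_{\mathcal B_4}\Theta+\eps)$. For large $T$ it follows that $V(p)<1-c_1$ with $c_1>0$, and Lemma \ref{iteration} applies.
\end{proof}

\subsection{Coverings}
In the presence of a cocompact group we need a cutoff only in the directions transverse to the diagonal. This lets us reach the critical exponent.

\begin{theorem}\label{four}
Let $M$ be a normal Riemannian covering of a closed manifold, and suppose that $\vol B(o,R)=O(R^4)$ as $R\to\infty$. Then every pair of points of $M$ has a successful co-adapted shift-coupling.
\end{theorem}

\begin{remark}
The dimension of $M$ is arbitrary. The theorem applies when the deck group is $\Z^d$ with $d\leq4$, or the discrete Heisenberg group.
\end{remark}

\begin{proof}
Write $\mathrm v(R)=\vol B(o,R)$, and let $F\subset M$ be a bounded measurable fundamental domain. Integration over $Q$ is integration over $M\times F$. The function $r(x,y)=d(x,y)$ is proper and Lipschitz on $Q$, and $\vol\{r\leq R\}\leq C\mathrm v(R+C)$.

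Fix $f$ vanishing near the diagonal, which is compact in $Q$. For $j\geq1$ let $V^{(j)}$ be the function $V$ obtained from $T=j$ and some $\chi$ equal to $1$ on $\{r\leq j\}$. Define $\nu^{(j)},P^{(j)},e_i^{(j)}$ accordingly. By (\ref{c3}), for $R\geq1$,
\begin{equation}\label{mass}
\limsup_{j\to\infty}\int_{\{r\leq R\}}\big(\nu^{(j)}+|\nabla V^{(j)}|^2\big)\leq CR^{-2}\mathrm v(2R+C)\leq CR^2 .
\end{equation}
Given $L\geq2$, let $\varphi$ equal $1$ for $r\leq L$, equal $\log(L^2/r)/\log L$ for $L\leq r\leq L^2$, and vanish elsewhere. Apply Lemma \ref{energy}, and use (\ref{mass}) on each of the $O(\log L)$ dyadic shells between $L$ and $L^2$. This gives
\[ \limsup_{j\to\infty}\int_{\{r\leq L\}}P^{(j)}\leq\frac C{\log L}. \]
Hence $P^{(j)}\to0$ in $L^1_{\rm loc}$. By (\ref{cross}) and (\ref{mass}), also $\nabla_1e_2^{(j)}\to0$ in $L^1_{\rm loc}$.

Let $K\subset M$ be a ball. We apply the $L^1$ Poincar\'e inequality in $x$ on a smooth bounded connected domain containing $K$ and $B(o,R)$. It shows that the difference between the averages of $e_2^{(j)}$ over $K\times F$ and over $B(o,R)\times F$ tends to zero. Using (\ref{mass}) again we get, for large $R$,
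\[ \limsup_{j\to\infty}\frac1{\vol K}\int_{K\times F}e_2^{(j)}\leq\frac C{R^2}\,\frac{\mathrm v(3R)}{\mathrm v(R)} . \]
Polynomial growth implies $\liminf_{R\to\infty}\mathrm v(3R)/\mathrm v(R)<\infty$, so the left side is zero. The same argument applies to $e_1^{(j)}$. Thus $\nabla V^{(j)}\to0$ in $L^2_{\rm loc}(Q)$.

All the $V^{(j)}$ vanish on one open set and $Q$ is connected, so $V^{(j)}\to0$ in $L^2_{\rm loc}$. Since $\Delta V^{(j)}\geq-2/j$ on $\{r<j\}$, the local maximum principle \cite[Theorem 8.17]{GT} shows that the convergence is locally uniform. Lemma \ref{iteration} now applies with $c=1/2$.
\end{proof}

\section{Unsuccessful Couplings}
\subsection{Periodic Metrics}
We now show that the exponent in Theorem \ref{four} cannot be raised to five. For matrices we write $K:K'=\tr(K^\top K')$. We use $|K|$ for the Hilbert--Schmidt norm and $\|K\|_1$ for the trace norm.

\begin{theorem}\label{five}
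Let $n\geq5$ and $0<\alpha<(n-4)/2$. There are a smooth $\Z^n$-periodic metric on $\R^n$ and a constant $C$ such that every co-adapted shift-coupling started at $(x,y)$ satisfies
\begin{equation}\label{decay}
\PP(X_t=Y_t\textrm{ for some }t)\leq C(1+|x-y|)^{-\alpha}.
\end{equation}
Moreover, no co-adapted shift-coupling started at two distinct points is successful.
\end{theorem}

Given a matrix field $A$, call a $2n\times2n$ matrix \emph{admissible at} $(x,y)$ if it is non-negative definite and of the form
\[ \Sigma=\begin{pmatrix}uA(x)&\Gamma\\ \Gamma^\top&vA(y)\end{pmatrix},\qquad u,v\geq0 . \]
Then $\Gamma=\sqrt{uv}\,A(x)^{1/2}OA(y)^{1/2}$ for a contraction $O$. Hence, for every matrix $K$,
\begin{equation}\label{nuclear}
|\Gamma:K|\leq\sqrt{uv}\,\big\|A(x)^{1/2}KA(y)^{1/2}\big\|_1 .
\end{equation}
The theorem will follow from the existence of one function which is superharmonic for all admissible matrices.

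\begin{proposition}\label{barrier}
Let $n$ and $\alpha$ be as above. There exist a smooth, $\Z^n$-periodic, positive definite symmetric matrix field $A$ with divergence free rows, and a smooth function $\Psi$ on $\R^n\times\R^n$, such that
\[ C^{-1}(1+|x-y|)^{-\alpha}\leq\Psi(x,y)\leq C(1+|x-y|)^{-\alpha} \]
and $\Sigma:D^2\Psi(x,y)\leq0$ whenever $\Sigma$ is admissible at $(x,y)$.
\end{proposition}

We postpone the proof to the next two subsections and first draw the consequences.

\begin{proof}[Proof of Theorem \ref{five}]
Define $g$ by (\ref{metric}). Then $\Delta_g=\rho^{-1}A:D^2$, so $(X,Y)$ is a local martingale in $\R^{2n}$. By the Kunita--Watanabe inequality its bracket has a density with respect to $dS^1+dS^2$, and this density is admissible at $(X,Y)$. It\^o's formula shows that $\Psi(X,Y)$ is a positive supermartingale. Since $\Psi$ is bounded below on the diagonal, optional stopping gives (\ref{decay}). The same bound holds conditionally at any finite stopping time.

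Choose $R$ with $C(1+R)^{-\alpha}\leq1/2$. It remains to treat $0<|x-y|<R$. Stop $X-Y$ when its norm reaches $0$ or $R$. This gives a bounded martingale with mean $x-y$, so its limit is non-zero with probability at least $|x-y|/R$. On that event the particles either never meet, or first reach distance $R$. Hence they fail to meet with probability at least $|x-y|/(2R)$.
\end{proof}

\begin{corollary}\label{doubling}
Let $A$ be as in Proposition \ref{barrier}, put $A_R(x)=A(Rx)$, and let $B$ be the unit ball of $\R^n$. Let $\omega\geq0$ be continuous on $\overline B\times\overline B$, at least $1$ on the boundary, and $C^2$ off the diagonal. Suppose that at each interior point off the diagonal there is a matrix $\Sigma$, admissible for $A_R$, with $\Sigma:D^2\omega<0$. Then
\[ \omega(x,y)\geq1-C(1+R|x-y|)^{-\alpha}, \]
with $C$ independent of $R$ and $\omega$.
\end{corollary}

\begin{proof}
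Multiply $\Psi$ by a constant so that $\Psi\geq1$ on the diagonal. The function $\omega(x,y)+\Psi(Rx,Ry)$ is at least $1$ on the boundary and on the diagonal. It has no local minimum elsewhere, since $\Sigma:D^2$ of it is negative for some $\Sigma\geq0$. So it is at least $1$ everywhere.
\end{proof}

\begin{remark}
The hypotheses on $\omega$ are those under which the maximum principle in doubled variables gives $h(x)-h(y)\leq\omega(x,y)$ for all solutions $0\leq h\leq1$ of $A_R:D^2h=\dv(A_R\nabla h)=0$. The ellipticity constants of $A_R$ do not depend on $R$. So the De Giorgi--Nash and Krylov--Safonov theorems each give a modulus of continuity independent of $R$, while by the corollary no choice of $\omega$ does.
\end{remark}

\subsection{A Model Function and a Model Cell}
The proof of Proposition \ref{barrier} has two ingredients. The first is a function of $z=x-y$ which is superharmonic with room to spare. It must also be concave near $\Z^n$, where the two particles see the same medium. Let
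\[ S(K)=\tr K+|K|,\qquad \Phi_0(z)=(1+|z|^2)^{-\alpha/2},\qquad w(z)=(1+|z|^2)^{-1-\alpha/2}. \]
The function $S$ is subadditive and positively homogeneous, and every derivative of $w$ is $O(w)$.

\begin{lemma}\label{model}
There are $c,\eta>0$ and a smooth even function $\Phi$ with $\Phi_0\leq\Phi\leq C\Phi_0$ such that $K(z)=D^2\Phi(z)/w(z)$ has the following properties:
\begin{enumerate}
\item[1)] $K$ and each of its derivatives are bounded.
\item[2)] $S(K(z))\leq-8c$ for all $z$.
\item[3)] $K(z)\leq-I$ if $\dist(z,\Z^n)\leq3\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $e=z/|z|$ and $\tau=(\alpha+2)|z|^2/(1+|z|^2)$ we have $D^2\Phi_0=-\alpha w(I-\tau ee^\top)$. Therefore
\[ S(D^2\Phi_0)=-\alpha w\Big(n-\tau-\sqrt{n-2\tau+\tau^2}\Big). \]
Now $(n-\tau)^2-(n-2\tau+\tau^2)=(n-1)(n-2\tau)$ and $\tau\leq\alpha+2<n/2$. So $S(D^2\Phi_0)\leq-9cw$ for some $c>0$. This is the only place where $n\geq5$ is needed.

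Since $D^2\Phi_0(0)=-\alpha I$, there are $r_0,k>0$ such that
\[ kD^2\Phi_0(z)\leq-\big(2+\sup|D^2\Phi_0|/w\big)I\qquad\textrm{for } |z|\leq r_0 . \]
Let $0\leq\vartheta\leq1$ be smooth and even, equal to $1$ for $|z|\leq1/4$ and to $0$ for $|z|\geq1/3$. For small $t>0$ let $\beta$ be the periodic extension of $kt^2\vartheta(z)\Phi_0(z/t)$ from the unit cube centered at $0$. Then $|\beta|+|\nabla\beta|=O(t)$, and on that cube
\[ D^2\beta(z)=k\vartheta(z)(D^2\Phi_0)(z/t)+O(t). \]
In particular $S(D^2\beta)\leq O(t)$. For $\Phi=\Phi_0+w\beta$ we have
\[ K=D^2\Phi_0/w+D^2\beta+O(t) \]
uniformly on $\R^n$. All the claims follow on fixing a small $t$ and taking $\eta=r_0t/3$.
\end{proof}

By (\ref{nuclear}), correlation between the particles is measured by a trace norm, whereas Lemma \ref{model} leaves room only for a Hilbert--Schmidt norm. The second ingredient is a medium which is nearly of rank one, so that the two norms nearly agree.

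In $\T^n=\R^n/\Z^n$ consider the circle in the $i$th coordinate direction through the point $\frac i{n+1}(1,\ldots,1)$. These $n$ circles are disjoint. Choose smooth functions $\theta_i(s)\geq0$ of mean $1$, with disjoint supports, such that $\theta_i$ is independent of $s_i$. For $0<\delta<1$ let
\[ A_0(s)=\delta I+(1-\delta)\operatorname{diag}\big(\theta_1(s),\ldots,\theta_n(s)\big). \]
This field is divergence free and has mean $I$. Let $\mathcal K$ be a closed ball of symmetric matrices containing all values of $K(z)$, and put
\[ m(K,s,s')=\big\|A_0(s)^{1/2}KA_0(s')^{1/2}\big\|_1 . \]
For $\delta=0$ the matrix inside the norm has at most one non-zero entry. Hence, as $\delta\to0$, the function $m^2$ converges uniformly on $\mathcal K\times\T^n\times\T^n$ to $\sum_{i,l}\theta_i(s)\theta_l(s')K_{il}^2$, whose mean in $(s,s')$ is $|K|^2$. We can therefore fix $\delta>0$ and a smooth function $q(K,s,s')>0$ such that, for $K\in\mathcal K$,
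\begin{equation}\label{q}
\sqrt q\geq m+c,\qquad \gamma(K):=\Big(\iint q\,ds\,ds'\Big)^{1/2}\leq|K|+3c .
\end{equation}
In particular,
\begin{equation}\label{slack}
\tr K(z)+\gamma(K(z))\leq-5c .
\end{equation}
Factor $q=\lambda\mu$, where
\[ \lambda(K,s)=\frac1{\gamma(K)}\int q(K,s,s')\,ds',\qquad \mu(K,s,s')=\frac{q(K,s,s')}{\lambda(K,s)} . \]
Then $\int\lambda\,ds=\gamma$, and $\int\mu\,ds'=\gamma$ for every $s$.

The operator $A_0:D^2$ on $\T^n$ is elliptic and self-adjoint, and its kernel consists of the constants. So the equations
\begin{align*}
A_0(s):D_s^2\psi_0(K,s)&=\tr K-A_0(s):K,\\
A_0(s):D_s^2\psi_1(K,s)&=\gamma(K)-\lambda(K,s),\\
A_0(s'):D_{s'}^2\psi_2(K,s,s')&=\gamma(K)-\mu(K,s,s')
\end{align*}
have unique solutions of mean zero in the last variable. These solutions are smooth in all variables.

\subsection{Construction of the Metric}
We now prove Proposition \ref{barrier}. The medium is made of copies of $A_0$, with a very different period in each of many small cubes.

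\begin{proof}
\emph{The coefficients.} Fix an integer $N>\sqrt n/\eta$ and cut $\T^n$ into cubes $I_j$ of side $1/N$, $1\leq j\leq N^n$. If $\dist(x-y,\Z^n)\geq\eta$, then $x$ and $y$ do not project to the same cube. For a small $h>0$, the \emph{layer} is the set of $x$ with $\dist(x_i,N^{-1}\Z)<h$ for some $i$. The \emph{core} of $I_j$ is its part outside the layer.

Choose smooth periodic cutoffs $\sigma_j,\tilde\sigma_j$ with values in $[0,1]$ and supports in the interior of $I_j$. We require that $\sigma_j=1$ near the core and that $\tilde\sigma_j=1$ near the support of $\sigma_j$. Let $\eps$ be the reciprocal of a large integer and put $\eps_j=\eps^j$.

For a function $\phi$ let $\mathcal D_i\phi$ be the symmetric matrix field whose only non-zero entries are
\[ (\mathcal D_i\phi)_{ii}=\sum_{l\neq i}\partial_l^2\phi,\qquad (\mathcal D_i\phi)_{ll}=\partial_i^2\phi,\qquad (\mathcal D_i\phi)_{il}=(\mathcal D_i\phi)_{li}=-\partial_i\partial_l\phi, \]
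for $l\neq i$. Its rows are divergence free. Let $\phi_i$ be periodic and independent of $s_i$, with Euclidean Laplacian $(1-\delta)(\theta_i-1)$. Then $A_0=I+\sum_i\mathcal D_i\phi_i$. Define
\[ A(x)=I+\sum_{i,j}\mathcal D_i\big(\eps_j^2\,\tilde\sigma_j(x)\,\phi_i(x/\eps_j)\big). \]
This field is periodic and divergence free, and it equals $A_0(x/\eps_j)$ on the support of $\sigma_j$. For fixed $h$ it differs by $O(\eps)$ from $I+\sum_j\tilde\sigma_j(A_0(x/\eps_j)-I)$. So $\Lambda^{-1}I\leq A\leq\Lambda I$ once $\eps$ is small, where $\Lambda$ depends only on $A_0$.

We will choose a large constant $J$, then $h$, and then $\eps$. We write $o(1)$ for any quantity bounded, uniformly in $x$ and $y$, by $C(J)h+C(J,h)\eps$.

\emph{The correctors.} Let $0\leq b_0\leq1$ be a smooth $1/N$-periodic function on $\R$ which equals $1$ within distance $h$ of $N^{-1}\Z$ and vanishes beyond distance $2h$. Its mean $\bar b_0$ is at most $4Nh$. Let $\ell_0$ be the periodic solution with mean zero of $\ell_0''=J(\bar b_0-b_0)$, and put $\ell(x)=\sum_i\ell_0(x_i)$. Then
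\begin{equation}\label{layer}
|\ell|+|\nabla\ell|=o(1),\qquad A:D^2\ell\leq-\Lambda^{-1}J\,\mathbf 1_{\rm layer}+o(1).
\end{equation}
With $z=x-y$ and $K=K(z)=K(-z)$, define
\begin{multline*}
H(x,y)=\ell(x)+\sum_j\eps_j^2\sigma_j(x)\psi_0\Big(K,\frac x{\eps_j}\Big)\\
+\sum_{j<k}\sigma_j(x)\sigma_k(y)\Big[\eps_j^2\psi_1\Big(K,\frac x{\eps_j}\Big)+\eps_k^2\psi_2\Big(K,\frac x{\eps_j},\frac y{\eps_k}\Big)\Big].
\end{multline*}
Let $U=w(z)\big(H(x,y)+H(y,x)\big)$ and $\Psi_0=\Phi(z)+U$. Both are symmetric in $x$ and $y$. By part 1) of Lemma \ref{model}, and since $\eps_k/\eps_j\leq\eps$ for $j<k$,
\begin{equation}\label{errors}
|U|+|\nabla U|=o(1)w,\qquad D_xD_y\Psi_0=w\big(-K+o(1)\big).
\end{equation}

In $D_x^2\Psi_0$, a term containing some $\psi_i$ contributes more than $o(1)w$ only when both derivatives fall on its last variable. Put $\pi_{jk}=\lambda(K,x/\eps_j)$ if $j<k$, and $\pi_{jk}=\mu(K,y/\eps_k,x/\eps_j)$ if $j>k$. The equations for the $\psi_i$ give, for $x\in I_j$,
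\begin{multline}\label{xx}
\frac{A(x):D_x^2\Psi_0}w=\big(1-\sigma_j(x)\big)A(x):K+A(x):D^2\ell(x)\\
+\sigma_j(x)\Big(\tr K+\sum_{k\neq j}\sigma_k(y)(\gamma-\pi_{jk})\Big)+o(1).
\end{multline}

\emph{Away from the lattice.} We claim that the parameters can be chosen so that
\begin{equation}\label{away}
\Sigma:D^2\Psi_0\leq-cw(u+v)\qquad\textrm{if } \dist(z,\Z^n)\geq\eta,
\end{equation}
for every admissible $\Sigma$. Set
\[ \mathsf a=-\frac{A(x):D_x^2\Psi_0}w-c,\qquad \mathsf b=-\frac{A(y):D_y^2\Psi_0}w-c, \]
and $\mathsf m=w^{-1}\|A(x)^{1/2}D_xD_y\Psi_0\,A(y)^{1/2}\|_1$. By (\ref{nuclear}) it suffices to show that $\mathsf a,\mathsf b\geq0$ and $\mathsf m^2\leq\mathsf{ab}$.

Suppose that the errors $o(1)$ are small enough. If $x$ is in the core of $I_j$, then (\ref{xx}), (\ref{slack}) and (\ref{layer}) give
\[ \mathsf a\geq3c+\sum_{k\neq j}\sigma_k(y)\pi_{jk}. \]
If $x$ is in the layer, they give $\mathsf a\geq J/\Lambda-C_1$. The corresponding bounds hold for $\mathsf b$. By (\ref{errors}) we always have $\mathsf m\leq C_2$. Here $C_1$ and $C_2$ do not depend on $J$, $h$ or $\eps$. Fix $J$ so that
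\[ J/\Lambda-C_1\geq\max\big(3c,\ C_2^2/(3c)\big). \]
Then $\mathsf a,\mathsf b\geq3c$ everywhere, and $\mathsf{ab}\geq\mathsf m^2$ if either point lies in the layer.

Otherwise the two points lie in the cores of different cubes $I_j$ and $I_k$. By symmetry we may assume $j<k$. Then (\ref{q}) and (\ref{errors}) give
\[ \mathsf{ab}\geq\lambda\mu=q\geq(m+c)^2\geq\mathsf m^2, \]
where $\lambda,\mu,q,m$ are evaluated at $s=x/\eps_j$, $s'=y/\eps_k$. This proves (\ref{away}).

\emph{Near the lattice.} Fix a smooth periodic function $\zeta_0(z)$ with values in $[0,1]$, vanishing where $\dist(z,\Z^n)\leq\eta$ and equal to $1$ where $\dist(z,\Z^n)\geq2\eta$. Let $\zeta=\zeta_0^2$, so that $|\nabla\zeta|\leq C\sqrt\zeta$, and define
\[ \Psi=\Phi(z)+\zeta(z)U . \]
For admissible $\Sigma$ put $\Xi=uA(x)+vA(y)-\Gamma-\Gamma^\top$ and $t=\tr\Xi$. Then $\Xi\geq0$ and $t\leq2n\Lambda(u+v)$, and $\Sigma:D^2$ acts on functions of $z$ as $\Xi:D_z^2$. Hence
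\[ \Sigma:D^2\Psi=(1-\zeta)\,\Xi:D^2\Phi+\zeta\,\Sigma:D^2\Psi_0+U\,\Xi:D^2\zeta+2\la\Sigma\nabla\zeta,\nabla U\ra, \]
where the gradients in the last term are taken in $(x,y)$. If $\dist(z,\Z^n)>2\eta$, this is non-positive by (\ref{away}).

Otherwise we use part 3) of Lemma \ref{model}, together with (\ref{away}), (\ref{errors}) and the Cauchy--Schwarz inequality for $\Sigma$. We get
\[ \frac{\Sigma:D^2\Psi}w\leq-(1-\zeta)t-c\zeta(u+v)+o(1)\Big(t+\sqrt{\zeta t(u+v)}\Big). \]
Because $t\leq2n\Lambda(u+v)$, there is $c'>0$, independent of $h$ and $\eps$, such that
\[ (1-\zeta)t+c\zeta(u+v)\geq c'\big(t+\zeta(u+v)\big). \]
This absorbs the error term once $h$ and then $\eps$ are small. Thus $\Sigma:D^2\Psi\leq0$ everywhere.

Finally, $|U|=o(1)w$ and $w\leq\Phi_0$, so $\Phi_0/2\leq\Psi\leq C\Phi_0$.
\end{proof}

\end{document}
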